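\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\AC}{\mathsf{AC}}
\newcommand{\MAJ}{\mathrm{MAJ}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\edeg}{edeg}

\title{Lower Bounds for the Coin Problem\\ for Formulas and Oracle Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

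\begin{document}
\maketitle

\begin{abstract}
We show that every Boolean formula over the full binary basis which distinguishes fair coins from coins of bias $\delta$ has size $\Omega(\delta^{-2-c})$, for an absolute constant $c>0$. The bound $\Omega(\delta^{-2})$ holds simply because that many tosses are needed. A larger exponent was known for read-once formulas \cite{Bop89,DZ97}, but not, to our knowledge, for general formulas, even over the De Morgan basis. The result follows from a structural theorem: the level-one Fourier coefficients of a formula of size $s$ have absolute sum $O(s^{1/2-c})$.

The proof carries the degree reduction method of Chatterjee, Kumar, She and Volk \cite{CKSV19} over to Boolean formulas. We show that, up to an error of small rank, multiplying by a formula of size $s$ raises the degree of polynomials by only $O(s^{1/2-c})$, and that Smolensky's lower bound survives such an error.

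The same method shows that an \emph{arbitrary} gate of fan-in $k$ costs about $\sqrt{k}$, rather than $k$, in degree. For $\AC^0[p]$ circuits with $r$ layers of such gates, this determines the fan-in needed for the coin problem and for majority up to polylogarithmic factors. It closes the gap between $n^{1/(2r)}$ and $n^{1/r}$ left by Oliveira and Santhanam \cite{OS15}.
\end{abstract}

\section{Introduction}

Deciding whether a coin is fair is among the simplest statistical tasks. If the alternative is a bias of $\delta$, then $\Theta(\delta^{-2})$ tosses are necessary, and counting the heads among that many tosses is sufficient. Since counting has circuits of linear size, a Boolean circuit needs asymptotically no more gates than tosses.

For weaker models the computation can cost more than the data. This is studied under the names \emph{amplification} and \emph{the coin problem}. It has led to short monotone formulas for majority \cite{Val84}, to pseudorandom generators for branching programs \cite{BV10}, and to hierarchy theorems for constant depth circuits \cite{LSSTV19}.

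For formulas, Valiant's amplifier \cite{Val84} gives an upper bound of about $\delta^{-3.27}$, and this exponent is optimal if every toss is read only once \cite{Bop89,DZ97}. A general formula may read a toss many times. Its subformulas are then correlated, and the read-once arguments no longer apply. This leaves a basic question: can general formulas, like circuits, solve the coin problem in size close to $\delta^{-2}$? We show that they cannot.

\subsection{Formulas and the coin problem}

\begin{definition}
A \emph{formula} is a rooted binary tree whose leaves are labeled by variables and whose gates are labeled by arbitrary functions $\{0,1\}^2\to\{0,1\}$. Its \emph{size} is its number of leaves.

Let $0<\delta\le 1/2$, and let $\Pr_\delta$ refer to independent bits which equal $1$ with probability $(1+\delta)/2$. A function $f:\{0,1\}^n\to\{0,1\}$ \emph{solves the $\delta$-coin problem} if $\Pr_\delta[f=1]-\Pr_0[f=1]\ge 1/3$. The number $n$ of tosses is unrestricted.
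\end{definition}

\paragraph*{Leaf labels.} We also consider a stronger model, in which a leaf may be labeled by any polynomial over $\F_2$ of degree at most $\Delta\ge1$. Already for $\Delta=1$, a parity of any number of variables then counts as one leaf.

\paragraph*{Level-one coefficients.} Let $I_i(f)=\mathbb{E}[f\mid x_i=1]-\mathbb{E}[f\mid x_i=0]$ for uniform $x$, and let $L_1(f)=\sum_i|I_i(f)|$. This is the absolute sum of the level-one Fourier coefficients of $(-1)^f$. For monotone $f$ it is the total influence. A formula of size $s$ with variables at its leaves depends on at most $s$ variables, so $L_1(f)\le\sqrt{s}$ by Cauchy--Schwarz.

\subsection{Lower bounds for formulas}

Our main result is the following.

\begin{theorem}\label{thm:coin}
There is an absolute constant $c>0$ such that every formula which solves the $\delta$-coin problem has size $\Omega(\delta^{-2-c})$. With leaf labels of degree at most $\Delta$, the bound is $\Omega((\Delta\delta)^{-2-c})$.
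\end{theorem}

It comes from a polynomial improvement of the Cauchy--Schwarz bound, valid for all formulas.

\begin{theorem}\label{thm:fourier}
There is an absolute constant $c>0$ such that if $f$ has a formula of size $s$ with leaf labels of degree at most $\Delta$, then
\[
L_1(f)=O(\Delta s^{1/2-c}).
\]
Moreover, for odd $n$ and uniform $x$, $\ \Pr[f(x)=\MAJ_n(x)]\le \frac12+O\big((\Delta s^{1/2-c}/\sqrt n)^{4/5}\big)$.
\end{theorem}

In particular, a monotone function with a formula of size $s$, monotone or not, has total influence $O(s^{1/2-c})$. The constant $c$ comes from a limiting argument. We do not estimate it, and we do not determine the optimal exponent.

\subsection{Lower bounds for oracle circuits}

Fix a prime $p$. An \emph{oracle circuit} has unbounded fan-in AND, OR and $\mathrm{MOD}_p$ gates, negations, and \emph{oracle gates}, which compute arbitrary Boolean functions. Its size is its number of wires.

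\begin{theorem}\label{thm:oracle}
Suppose that an oracle circuit of size $S\ge2$ and depth $\ell$ solves the $\delta$-coin problem, that its oracle gates have fan-in at most $k$, and that each path contains at most $r$ of them. Then $k^r\ge \delta^{-2}/O(\log S)^{3\ell}$.
\end{theorem}

A bounded-error randomized circuit for $\MAJ_n$ yields, after constantly many repetitions, a solution of the coin problem with $\delta=O(1/\sqrt n)$. In constant depth and polynomial size it therefore needs $k\ge n^{1/r}/(\log n)^{O(1)}$. Both bounds are tight up to polylogarithmic factors, since $n$ bits can be counted by $r$ layers of gates of fan-in $O(n^{1/r}\log n)$.

\subsection{Previous work}

\paragraph*{Formulas.} Boppana \cite{Bop89} proved that the exponent of Valiant's amplifier is optimal for monotone read-once formulas. Dubiner and Zwick \cite{DZ97} extended this to read-once formulas with negations and parity gates. These are the results closest to Theorem~\ref{thm:coin}, and both use the independence of the two inputs of a gate.

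For general De Morgan formulas, the bounds on sensitivity and Fourier growth in \cite{GKR12,Tal17} give $O(\sqrt s)$ at level one, and hence only $\Omega(\delta^{-2})$ for the coin problem. Agrawal \cite{Agr20} discusses the relation between the two quantities. Lower bounds for computing majority \emph{exactly} \cite{Khr71,FMP82} do not transfer either. They rely on inputs very close to the threshold, where a solution of the coin problem may answer arbitrarily. For example, Khrapchenko's bound of $\Omega(n^2)$ drops to the trivial $\Omega(n)$ once a gap of $\sqrt n$ is promised.

For polynomials of degree $d$ over $\F_2$, the bound $L_1=O(d)$ is known \cite{CHLT19,LSSTV19}, by an extension of Smolensky's argument \cite{Smo93}. It cannot be applied directly, because a formula of size $s$ can have degree $s$.

\paragraph*{Oracle circuits.} In the compression games of \cite{CS12,OS15}, an $\AC^0[p]$ circuit sends short messages to computationally unbounded parties. Each bit of a reply is an oracle gate, and each round is a layer of such gates. Oliveira and Santhanam \cite{OS15} proved a nearly linear lower bound for majority in the deterministic game with one unbounded party. For the randomized game with many parties and $r$ rounds, they placed the cost between $n^{1/(2r)}$ and $n^{1/r}$, up to polylogarithmic factors. The gap arises because the method of Razborov and Smolensky \cite{Raz87,Smo93} charges degree $k$ for a gate of fan-in $k$. Theorem~\ref{thm:oracle} shows that the upper bound is the right one.

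\subsection{Proof overview}

Chatterjee, Kumar, She and Volk \cite{CKSV19} prove quadratic lower bounds for algebraic branching programs and formulas in two steps. They cut the computation at a few vertices, which lowers its degree but introduces a structured error, and they repeat this with costs that form a geometric series. They then apply a dimension argument for low degree computations which tolerates the error. We follow this plan, with a notion of error suited to Boolean functions.

\paragraph*{The robust lower bound.} We view a Boolean function $f$ as the operator of multiplication by $f$ on multilinear polynomials, and we allow errors of small \emph{rank}. This operator splits into blocks of dimension one, which do not raise the degree, and blocks of dimension two, called \emph{arcs}, which raise it by their \emph{length}. Smolensky's argument bounds $L_1(f)$ in terms of the total length of the arcs, so a few long arcs do no harm.

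\paragraph*{Degree reduction.} We let the notion of degree vary. The possible degree functions form a metric space of nonpositive curvature. The sum of the squared arc lengths of $f$ is twice the squared distance $D(f)$ to the degree functions which $f$ does not raise. Curvature and commutativity give $D(f)\le\sum_jD(g_j)$ whenever $f$ is a function of $g_1,\dots,g_k$. This inequality takes the place of independence. Using it to halve the rank of the error repeatedly gives the cost $\sqrt k$ per gate, and Theorem~\ref{thm:oracle}.

\paragraph*{Going below the square root.} For formulas, the same inequality only gives $O(\sqrt s)$. By cutting the formula, it is enough to improve this to $o(\sqrt s)$. If that were impossible, there would be large formulas at whose top gates the squared lengths add up with almost no loss. We show that at such a gate the lengths themselves also add up. This makes the lengths grow faster than the square root of the size, which is a contradiction.

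\section{Notations and Preliminaries}

Logarithms are binary, $x_+=\max(x,0)$, and $\med$ is the median of three numbers. A norm on real vectors is \emph{symmetric} if it is invariant under permutations and sign changes of the coordinates. Throughout, $\K$ is a finite field with a fixed element $\omega\ne0,1$, and $H$ is a finite dimensional vector space over $\K$.

\subsection{Filtrations}

A \emph{filtration} $X$ of $H$ is obtained by giving each vector of a basis a real degree, and letting $X(v)$ be the largest degree of a basis vector occurring in $v$. Any basis from which $X$ arises in this way is \emph{adapted} to $X$. We write $X_t=\{v:X(v)\le t\}$. For $a\in\mathbb{R}$ and an invertible operator $u$, we put $(X+a)_t=X_{t-a}$ and $(uX)_t=u(X_t)$.

Any two flags of subspaces have a common adapted basis, and hence so do any two filtrations $X,Y$. If $(e_i)$ is such a basis, let
\[
[X,Y]=\big(X(e_i)-Y(e_i)\big)_i .
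\]
Up to order, this vector is determined by the numbers $\dim(X_a\cap Y_b)$. Let $d(X,Y)$ be its $\ell_2$ norm, $d_1(X,Y)$ its $\ell_1$ norm, $\rk(X,Y)$ its number of nonzero entries, and $n_+(X,Y)$ its number of positive entries. Counting basis vectors gives
\begin{equation}\label{eq:l1}
d_1(X,Y)=\int\dim\frac{X_t+Y_t}{X_t\cap Y_t}\,dt .
\end{equation}

If $\psi:\mathbb{R}^2\to\mathbb{R}$ is nondecreasing in both arguments, let $\psi(X,Y)$ be the filtration which gives $e_i$ the degree $\psi(X(e_i),Y(e_i))$. Since $\psi(X,Y)_t=\sum_{\psi(a,b)\le t}X_a\cap Y_b$, it does not depend on the basis, and $u\psi(X,Y)=\psi(uX,uY)$. In particular, $\min(X,Y)_t=X_t+Y_t$ and $\max(X,Y)_t=X_t\cap Y_t$.

The next lemma belongs to the theory of buildings (see \cite{Cor14}). We include a proof.

\begin{lemma}\label{lem:metric}
Let $\|\cdot\|$ be a symmetric norm.
\begin{enumerate}
\item Each of $\|[X,Y]\|$, $n_+(X,Y)$ and $\rk(X,Y)$ satisfies the triangle inequality.
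\item If $\psi$ is $L$-Lipschitz in its first argument, then $\|[\psi(X,Y),\psi(X',Y)]\|\le L\|[X,X']\|$. The same holds for the second argument.
\item Under $d$, the filtrations form a complete $\mathrm{CAT}(0)$ space, with geodesics $X^\tau=(1-\tau)X+\tau X'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number $n_+(X,Y)$ is the least codimension of a subspace on which $X\le Y$. This gives the triangle inequality for $n_+$, and hence for $\rk$.

Let $(e_i)$ be adapted to $X$ and $X'$. Split $[0,1]$ into finitely many closed intervals, on each of which one ordering of the $e_i$ sorts their $X^\tau$-degrees. On such an interval, choose a basis adapted to $Y$ and to the complete flag given by this ordering. It is adapted to every $X^\tau$ in the interval, with the same degrees as $(e_i)$. Computing in this basis, $\|[X^\tau,Y]\|$ changes at rate at most $\|[X,X']\|$, and $\psi(X^\tau,Y)$ moves at speed at most $L\|[X,X']\|$. Summing over the intervals proves item 1, and then item 2.

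For item 3, let $\tr$ denote the sum of the degrees of an adapted basis. Let $\langle X,Y\rangle$ be the inner product of the two degree vectors in a common adapted basis. For large $a$,
\[
\langle X^\tau,Y\rangle=a\tr X^\tau-\int_{-\infty}^a\tr(X^\tau|_{Y_t})\,dt .
\]
For a subspace $U$, $\tr(X^\tau|_U)$ is the maximum of $\sum_{i\in I}X^\tau(e_i)$ over the sets $I$ indexing nonzero Pl\"ucker coordinates of $U$. It is therefore convex in $\tau$, and $\langle X^\tau,Y\rangle$ is concave. Expanding the squares gives the $\mathrm{CAT}(0)$ inequality
\[
d(X^\tau,Y)^2\le(1-\tau)d(X,Y)^2+\tau d(X',Y)^2-\tau(1-\tau)d(X,X')^2 .
\]
The space is complete because it is a finite union of Euclidean spaces, one for each basis.
\end{proof}

We use two standard properties of complete $\mathrm{CAT}(0)$ spaces \cite[Section 2]{Stu03}. First, a nonempty closed convex set $C$ has a unique point $\pi X$ nearest to $X$, and
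\begin{equation}\label{eq:proj}
d(X,Z)^2\ge d(X,\pi X)^2+d(\pi X,Z)^2\qquad\text{for all }Z\in C .
\end{equation}
Second, any four points, with distances $d_{ij}$, satisfy Reshetnyak's inequality
\begin{equation}\label{eq:quad}
d_{13}^2+d_{24}^2\le d_{23}^2+d_{41}^2+2d_{12}d_{34}.
\end{equation}

\subsection{A decomposition lemma}

Let $f$ be an idempotent operator on $H$. The following normal form is a version of the classical description of a flag relative to two complementary subspaces \cite{MO90}.

\begin{lemma}\label{lem:arcs}
Every filtration $X$ has an adapted basis consisting of eigenvectors of $f$ and of pairs $(b_i,fb_i)$ with $X(b_i)<X(fb_i)$. The basis stays adapted, with the same degrees, if each $fb_i$ is replaced by $(1-f)b_i$.
\end{lemma}

\begin{proof}
Choose a basis $(e_i)$ of $\im f$ adapted to the two filtrations $f(X_t)$ and $X_t\cap\im f$, with degrees $a_i\le a_i'$ respectively. Choose $b_i\in X_{a_i}$ with $fb_i=e_i$, taking $b_i=e_i$ if $a_i=a_i'$. The $b_i$, together with any adapted basis of $\ker f$, are adapted to $X$.

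Consider the indices with $a_i<a_i'$. A combination of the vectors $b_i-e_i\in\ker f$ has as its degree the largest $a_i'$ that occurs in it. So these vectors extend to an adapted basis of $\ker f$. Finally, $b_i-e_i$ may be exchanged for $e_i$, since $b_i$ has smaller degree.
\end{proof}

We call such a pair an \emph{arc}, with \emph{bottom} $b_i$, \emph{top} $fb_i$ or $(1-f)b_i$, and \emph{length} $w_i=X(fb_i)-X(b_i)$. Thus $f$ and $1-f$ have the same arcs. Put $u_f=1+(\omega-1)f$. We say that $X$ is \emph{$f$-invariant} if $f(X_t)\subseteq X_t$ for all $t$, or equivalently if $u_fX=X$.

\begin{corollary}\label{cor:arcs}
Let $\lambda\ge0$.
\begin{enumerate}
\item $\sum_i(w_i-\lambda)_+=\int\rank(f:X_t\to H/X_{t+\lambda})\,dt$.
\item The number of arcs longer than $\lambda$ is the least rank of $f-L$, over all linear maps $L$ which raise degrees by at most $\lambda$.
\item The nonzero entries of $[u_fX,X]$ are the numbers $\pm w_i$. The midpoint $\pi_fX$ of $X$ and $u_fX$ gives both ends of each arc their average degree. It is a nearest $f$-invariant filtration to $X$ in every symmetric norm.
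\item If $W$ is $f$-invariant, then there are at most $\rk(X,W)$ arcs.
\end{enumerate}
\end{corollary}

\begin{proof}
The rank in item 1 counts the arcs with $X(b_i)\le t<X(fb_i)-\lambda$. For item 2, redefining $f$ to be zero on the bottoms of the long arcs gives a suitable $L$. Conversely, $f$ raises the degree of every nonzero combination of these bottoms by more than $\lambda$, so $f-L$ is injective on their span.

For item 3, the pair $(b_i,u_fb_i)$ is adapted to both $X$ and $u_fX$, with its two degrees exchanged. The midpoint is invariant, and any invariant $W$ satisfies $\|[u_fX,X]\|\le2\|[X,W]\|$. For item 4, $n_+(u_fX,X)\le n_+(u_fX,W)+n_+(W,X)=\rk(X,W)$.
\end{proof}

For a parameter $q\ge4$, let $z_1\ge z_2\ge\cdots$ be the absolute values of the entries of $[u_fX,X]$, and define
\[
\nu(f;X)=\max_k\ k^{1/q-1/2}\,(z_1^2+\dots+z_k^2)^{1/2}.
\]
This is a symmetric norm of $[u_fX,X]$. Let $\#_f(\lambda)$ be the number of arcs longer than $\lambda$. Then
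\begin{equation}\label{eq:tail}
\#_f(\lambda)\le(\nu(f;X)/\lambda)^q,\qquad\text{and}\qquad \nu(f;X)\le2b\ \text{ if }\ \#_f(\lambda)\le(b/\lambda)^q\text{ for all }\lambda>0 .
\end{equation}
The first bound holds because $z_k\le\nu(f;X) k^{-1/q}$. The second follows by summing $z_i^2\le b^2(i/2)^{-2/q}$.

\section{A lower bound for oracle circuits}

\subsection{A robust lower bound for functions of low effective degree}

Let $H$ be the space of functions $\{0,1\}^n\to\K$, and let $V$ be the degree of the representing multilinear polynomial. Boolean functions act on $H$ by multiplication, as commuting idempotents. The \emph{effective degree} of $f$ is
\[
\edeg(f)=2^{-n/q}\,\nu(f;V).
\]
It is at most the degree of $f$ over $\K$. By \eqref{eq:tail} and Corollary~\ref{cor:arcs}, multiplication by $f$ raises degrees by at most $\varepsilon^{-1/q}\edeg(f)$, up to an error of rank $\varepsilon2^n$. The next lemma is the argument of \cite{Smo93,CHLT19,LSSTV19}, in a form which tolerates this error.

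\begin{lemma}\label{lem:robust}
Let $\edeg(f)\le b$, where $b\ge1$. Then $L_1(f)\le3b$, and for odd $n$ we have $\Pr[f=\MAJ_n]\le\frac12+O((b/\sqrt n)^{4/5})$. If all restrictions of $f$, viewed as functions of $n$ variables, have effective degree at most $b$, then $\Pr_\delta[f=1]-\Pr_0[f=1]\le3b\delta$.
\end{lemma}

\begin{proof}
For an integer $t$, let $\rho(t)$ be the rank of $f:V_t\to H/V_t$. The kernel of this map is $K_0\oplus K_1$, where $K_j$ consists of the polynomials in $V_t$ supported on $f^{-1}(j)$. A polynomial in $V_t$ is determined by its values on any Hamming ball of radius $t$, and such a ball has $\dim V_t$ points. Bounding $\dim K_1$ by the ball around $0^n$ and $\dim K_0$ by the ball around $1^n$, we get
\begin{equation}\label{eq:balls}
\rho(t)\ge\sum_{|x|\ge n-t}f(x)-\sum_{|x|\le t}f(x).
\end{equation}
Summing over $0\le t<n$ gives $\sum_iw_i\ge\sum_xf(x)(2|x|-n)=2^{n-1}\sum_iI_i(f)$. Negating variables does not change the arc lengths, so we may assume that all $I_i(f)\ge0$. The $i$-th longest arc has length at most $b(2^n/i)^{1/4}$. Hence $\sum_iw_i\le\frac43b2^n$ and $L_1(f)\le3b$.

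For $t=(n-1)/2$, the right side of \eqref{eq:balls} is $2^n(\Pr[f=\MAJ_n]-\frac12)$. An arc counted by $\rho(t)$ is either longer than $\lambda$, or has a bottom with degree in $(t-\lambda,t]$. So $2^{-n}\rho(t)\le(b/\lambda)^4+O(\lambda/\sqrt n)$ for $\lambda\ge b$. We may assume that $b\le\sqrt n$, and take $\lambda=b^{4/5}n^{1/10}$.

Finally, to sample coins of bias $\tau\le1/2$, fix each variable to $1$ with probability $\tau$ and leave the others uniform. If $f'$ is the restricted function, then
\[
\frac{d}{d\tau}{\Pr}_\tau[f=1]=\frac{1}{2(1-\tau)}\,\mathbb{E}\sum_iI_i(f')\le3b. \qedhere
\]
\end{proof}

\subsection{A degree reduction procedure}

In this subsection $H$ and $V$ are arbitrary. For a set $\cP$ of idempotents, let $C_\cP$ be the set of filtrations invariant under all of them. It contains the constant filtrations. It is closed and convex, being the set of fixed points of a family of isometries. Let $\pi_\cP$ be the projection to $C_\cP$, and put $D(\cP;X)=d(X,\pi_\cP X)^2$. We omit the argument $X$ when it is $V$. Note that $D(f)=\frac12\sum_iw_i^2$, and that $D(f)\le D(\cP)$ if $f$ lies in the algebra generated by $\cP$.

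\begin{lemma}\label{lem:pyth}
Let the idempotents in $\cP\cup\cQ$ commute, and let $B=\pi_\cP V$. Then $\pi_\cQ B\in C_{\cP\cup\cQ}$, and
\[
d(V,\pi_\cQ B)^2\le D(\cP)+D(\cQ)-\Big(\sqrt{D(\cQ)}-\sqrt{D(\cQ;B)}\Big)^2 .
\]
In particular, $D(\cP\cup\cQ)\le D(\cP)+D(\cQ)$.
\end{lemma}

\begin{proof}
Let $A=\pi_\cQ B$ and $U=\pi_\cQ V$. For $g\in\cP$, the isometry $u_g$ fixes $B$ and preserves $C_\cQ$, so it fixes $A$. Applying \eqref{eq:quad} to $V,U,A,B$ gives
\[
d(V,A)^2+d(U,B)^2\le d(U,A)^2+d(B,V)^2+2d(V,U)d(A,B).
\]
By \eqref{eq:proj}, $d(U,B)^2\ge d(A,B)^2+d(U,A)^2$. Hence $d(V,A)^2\le D(\cP)+2d(V,U)d(A,B)-d(A,B)^2$, which is the stated bound.
\end{proof}

\begin{lemma}[Degree reduction]\label{lem:reduce}
Let $g_1,\dots,g_m$ be commuting idempotents, and let $a^2=\sum_j\nu(g_j)^2$. For every real $N>0$ there is a filtration $V'$ such that:
\begin{itemize}
\item $\|[V,V']\|_\infty\le2qaN^{-1/q}$;
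\item $\nu(g_j;V')\le\nu(g_j)$ for every $j$;
\item $\rk(V',W)\le N$ for some $W$ which is invariant under all the $g_j$.
\end{itemize}
\end{lemma}

\begin{proof}
For $N\ge\dim H$ take $V'=V$. It remains to pass from $2N$ to $N$, so let $X$ satisfy the lemma for $2N$. Each $g_j$ has at most $2N$ arcs in $X$, and therefore $d(u_{g_j}X,X)\le\nu(g_j)(4N)^{1/2-1/q}$. By Lemma~\ref{lem:pyth} there is an invariant $W$ with $d(X,W)\le aN^{1/2-1/q}$. So at most $N$ entries of $[X,W]$ exceed $t=aN^{-1/q}$ in absolute value.

Put $V'=\med(X-t,W,X+t)$. Then $\rk(V',W)\le N$. Since $u_{g_j}$ fixes $W$, the second item follows from Lemma~\ref{lem:metric}(2). Finally, $\|[V,V']\|_\infty\le2q\,2^{-1/q}t+t\le2qt$.
\end{proof}

\begin{corollary}\label{cor:sqrt}
Every idempotent $f$ in the algebra generated by $g_1,\dots,g_m$ satisfies $\nu(f)\le8q\big(\sum_j\nu(g_j)^2\big)^{1/2}$.
\end{corollary}

\begin{proof}
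With $V'$ as above and $\lambda=4qaN^{-1/q}$, we have $\#_f(\lambda)=n_+(u_fV,V+\lambda)\le n_+(u_fV',V')\le N$. This holds for every $N$, so \eqref{eq:tail} applies with $b=4qa$.
\end{proof}

\subsection{A lower bound for the general case}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
Let $\K=\F_{p^2}$ and $q=4+\log(pS)$. Call $(\sum_jc_jg_j)^{p-1}$, with $c_j\in\F_p$, a \emph{linear test} of its inputs $g_j$. Up to negation, a $\mathrm{MOD}_p$ gate is a linear test. Following Razborov \cite{Raz87}, replace each OR gate by an OR of $\lceil\log(100S)\rceil$ random linear tests, and treat AND gates dually. On each input, the output changes with probability at most $0.01$. So some choice of the tests leaves an advantage of at least $0.3$ in the coin problem.

Consider a linear test $f$ whose inputs have $\nu(g_j)\le b$. By Corollary~\ref{cor:arcs}(2), $\sum_jc_jg_j$ raises degrees by at most $\lambda$, up to an error of rank $S(b/\lambda)^q$. Hence $f$ raises degrees by at most $(p-1)\lambda$, up to an error of rank $pS(b/\lambda)^q\le(2b/\lambda)^q$. By \eqref{eq:tail}, $\nu(f)\le4pb$.

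By Corollary~\ref{cor:sqrt}, any gate of fan-in $j$ multiplies the largest effective degree of its inputs by at most $8q\sqrt j$. We use this for the oracle gates and for the new OR gates. It follows that the modified circuit, and each of its restrictions, has effective degree at most $k^{r/2}O(\log S)^{3\ell/2}$. By Lemma~\ref{lem:robust}, this quantity is at least $0.1/\delta$.
\end{proof}

\section{A lower bound for formulas}

From now on $\K=\F_4$ and $q=4$. We allow the leaves of a formula to be labeled by arbitrary commuting idempotents on any space $H$. Constants, and gates which ignore an input, can be eliminated. So we assume that every gate is $g+h$ or $gh$, up to complementing its inputs and its output.

Let $F(s)$ be the supremum of $\nu(\Phi)$, over all $H$ and $V$ and all formulas $\Phi$ with at most $s$ leaves whose labels have $\nu\le1$. Corollary~\ref{cor:sqrt} gives $F(s)\le32\sqrt s$. Our goal is the following improvement.

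\begin{theorem}\label{thm:degree}
There is an absolute constant $c>0$ such that $F(s)=O(s^{1/2-c})$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:coin} and~\ref{thm:fourier}]
Rescaling all degrees rescales $\nu$ by the same factor. So a formula of size $s$ with leaf labels of degree at most $\Delta$ has effective degree at most $\Delta F(s)$, and so do its restrictions. Lemma~\ref{lem:robust} now gives Theorem~\ref{thm:fourier}. It also shows that $\Delta F(s)\ge1/(9\delta)$ if the formula solves the coin problem, which gives Theorem~\ref{thm:coin}.
\end{proof}

\subsection{Cutting a formula}

A \emph{context} is a formula with one unlabeled leaf, called its hole. Its \emph{spine} is the path from the root to the hole, and its \emph{sides} are the subformulas hanging off the spine. As in \cite{CKSV19}, a context computes an affine function $\alpha z+\beta$ of the value $z$ placed in the hole. Here $\alpha$ is a product of sides and complements of sides, and $\beta$ is the value at $z=0$. So each of $\alpha,\beta$ is constant or has a formula with at most as many labeled leaves as the context.

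A \emph{piece} is a formula or a context. Its \emph{outputs} are its value in the first case, and $\alpha,\beta$ in the second. To \emph{cut} a piece is to assemble it from pieces on disjoint sets of leaves, by filling holes and applying gates. If the labeled leaves carry positive weights, $|\Gamma|$ denotes the total weight of the piece $\Gamma$.

\begin{lemma}\label{lem:cut}
Let $\eta\le M$. A formula of weight at most $M$, whose leaves have weight at most $\eta$, can be cut into at most $4M/\eta$ pieces of weight at most $2\eta$. It is computed from their outputs by a formula with at most $7M/\eta$ leaves.
\end{lemma}

\begin{proof}
Call a gate heavy if its subformula has weight more than $\eta$. We may assume that the root is heavy. There are $m\le M/\eta$ heavy gates without a heavy child, and we take their subformulas as pieces. There are $m-1$ gates with two heavy children. The other heavy gates form at most $2m$ paths, whose sides have weight at most $\eta$.

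Cut each path greedily into contexts of weight at most $2\eta$, all but one of weight more than $\eta$. This gives at most $3M/\eta$ contexts. Each contributes the two leaves $\alpha$ and $\beta$.
\end{proof}

\begin{claim}\label{clm:littleo}
$F(r)=o(\sqrt r)$ as $r\to\infty$.
\end{claim}

We first deduce the theorem from the claim.

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Fix $r\ge8$ with $F(14r)\le\sqrt r/2$. For $s\ge2r$, Lemma~\ref{lem:cut} with unit weights and $\eta=s/(2r)$ gives
\[
F(s)\le F(14r)\,F(s/r)\le\tfrac12\sqrt r\,F(s/r).
\]
Iterating, we obtain the theorem with $c=1/\log r$.
\end{proof}

\subsection{Reducing the number of arcs}

Degree reduction lets us prove Claim~\ref{clm:littleo} in a setting where every idempotent has few arcs.

\begin{definition}
A \emph{system} consists of a space $H$, a commutative algebra $\cA$ generated by idempotents on $H$, a filtration $V$, and a real $N>0$, such that $\rk(V,W)\le N$ for some $\cA$-invariant filtration $W$.
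\end{definition}

All idempotents below belong to $\cA$. \emph{In a system, we divide $d^2$, $D$ and $d_1$ by $N$.} This does not affect \eqref{eq:proj} or Lemma~\ref{lem:pyth}. If $f$ has arc lengths $w_i$ in $V$, let
\[
E(f)=d_1(V,\pi_fV)=\frac1N\sum_iw_i,\qquad R_f(\lambda)=\frac1N\sum_i(w_i-\lambda)_+,\qquad T_f(\lambda)=\frac1N\sum_i(w_i-\lambda)_+^2 .
\]
The \emph{mass} of $f$ is $\mu(f)=\nu(f)^2/\sqrt N$. We have $\#_f(\lambda)\le N\min(1,\mu(f)^2/\lambda^4)$. Integration and Cauchy--Schwarz give, for every $\lambda>0$,
\begin{equation}\label{eq:moments}
\begin{gathered}
D(f)\le\mu(f),\qquad R_f(\lambda)\le\mu(f)^2/\lambda^3,\qquad T_f(\lambda)\le\mu(f)^2/\lambda^2,\\
E(f)^2/2\le D(f)\le\lambda E(f)+\mu(f)^2/\lambda^2 .
\end{gathered}
\end{equation}
Corollary~\ref{cor:arcs}(1) and the subadditivity of rank give
\begin{equation}\label{eq:rules}
R_{g+h}(\lambda)\le R_g(\lambda)+R_h(\lambda),\qquad R_{gh}(2\lambda)\le R_g(\lambda)+R_h(\lambda).
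\end{equation}

We require the weight of a leaf to be at least the mass of its label. For a piece $\Gamma$, let $D(\Gamma)$ be the value of $D$ on its set of outputs. Then $D(\Gamma)\le|\Gamma|$ by Lemma~\ref{lem:pyth}. By Corollary~\ref{cor:sqrt}, each output has mass at most $K|\Gamma|$, where $K=32^2$. Taking $\lambda^2=2K^2|\Phi|/\theta$ in \eqref{eq:moments}, we see that for every $\theta>0$ there is $c_\theta>0$ such that every formula $\Phi$ satisfies
\begin{equation}\label{eq:lower}
D(\Phi)\ge\theta|\Phi|\quad\Longrightarrow\quad E(\Phi)\ge c_\theta\sqrt{|\Phi|}.
\end{equation}
We may always multiply all degrees by $\lambda$ and all weights by $\lambda^2$. This leaves $D(\Gamma)/|\Gamma|$ and $E(\Phi)/\sqrt{|\Phi|}$ unchanged.

We will work with sequences of systems. The index is suppressed, and $o(1)$ refers to the limit along the sequence. A sequence of pieces is \emph{fine} if its weight is bounded and its largest leaf weight tends to $0$.

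\begin{lemma}\label{lem:fine}
Every fine sequence of pieces satisfies $D(\Gamma)=o(1)$.
\end{lemma}

\begin{proof}[Proof of Claim~\ref{clm:littleo}, assuming Lemma~\ref{lem:fine}]
Suppose that for some $\varepsilon>0$ and arbitrarily large $r$ there is a formula $\Phi$ with at most $r$ leaves, each with $\nu\le1$, such that $\nu(\Phi)>\varepsilon\sqrt r$. Then for some $k$, the $k$ entries of $[u_\Phi V,V]$ of largest absolute value have $\ell_2$ norm more than $\varepsilon\sqrt r\,k^{1/4}$.

Apply Lemma~\ref{lem:reduce} to the leaves with $N=(32/\varepsilon)^4k$. Then $\|[V,V']\|_\infty\le\frac\varepsilon4\sqrt r\,k^{-1/4}$. By the triangle inequality for the norm just used,
\[
\|[u_\Phi V',V']\|_2\ge\tfrac\varepsilon2\sqrt r\,k^{1/4}=\tfrac{\varepsilon^2}{64}\sqrt r\,N^{1/4}.
\]
Multiply the degrees of $V'$ by $N^{1/4}/\sqrt r$. We get a system in which every leaf can be given weight $1/r$, while $D(\Phi)\ge(\varepsilon^2/128)^2$. This contradicts Lemma~\ref{lem:fine}.
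\end{proof}

It remains to prove Lemma~\ref{lem:fine}.

\subsection{Gates with almost no loss}

Call a filtration $X$ \emph{near} if $\rk(X,V)=O(N)$. Near filtrations satisfy $d_1(X,X')=O(d(X,X'))$ by Cauchy--Schwarz. Every idempotent $f$ has $O(N)$ arcs in a near filtration $X$, so $\pi_fX$ is near as well.

We also need an observation about nonnegative vectors $x,y$, sorted in decreasing order, with $O(N)$ nonzero entries. Say that $y$ \emph{dominates} $x$ if each partial sum of $x$ is at most the corresponding partial sum of $y$. In this case $\langle x,y-x\rangle\ge0$ by summation by parts, so $\|y-x\|_2^2\le\|y\|_2^2-\|x\|_2^2$. Hence
\begin{equation}\label{eq:dominate}
\|y\|_2^2-\|x\|_2^2=o(N)\quad\Longrightarrow\quad\|y\|_1-\|x\|_1=o(N).
\end{equation}

A sequence of idempotents $g$ is \emph{divisible} if for every $\eta>0$ there are sets $\cP$ of idempotents, of bounded cardinality, such that eventually $g$ lies in the algebra generated by $\cP$ and
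\[
\sum_{y\in\cP}\mu(y)^2\le\eta,\qquad D(\cP)=D(g)+o(1).
\]

\begin{lemma}\label{lem:gate}
Let $f=g+h$ or $f=gh$. Suppose that $g$ is divisible, that $D(g)$ and $D(h)$ are bounded, and that $D(f)=D(g)+D(h)-o(1)$. Then $E(f)\ge E(g)+E(h)-o(1)$.
\end{lemma}

\begin{proof}
Suppose first that $f=g+h$. The sum of the $k$ largest entries of a nonnegative vector $x$ is $\min_{\lambda\ge0}(k\lambda+\sum_i(x_i-\lambda)_+)$. So by \eqref{eq:rules}, the arc lengths of $g$ and $h$, taken together, dominate those of $f$. The lemma follows from \eqref{eq:dominate}.

Now let $f=gh$. Put $A=\pi_fV$, $B=\pi_gV$ and $A'=\pi_hB$. By Lemma~\ref{lem:pyth}, $A'$ is $f$-invariant, so
\[
D(f)\le d(V,A')^2\le D(g)+D(h)-\Big(\sqrt{D(h)}-\sqrt{D(h;B)}\Big)^2 .
\]
Hence $D(h;B)=D(h)+o(1)$, and $d(A,A')=o(1)$ by \eqref{eq:proj}. The map $\pi_g$ commutes with $u_h$. Being a midpoint, it is $1$-Lipschitz in every symmetric norm, by Lemma~\ref{lem:metric}(2). So the arc lengths of $h$ in $V$ dominate those in $B$. By \eqref{eq:dominate}, $d_1(B,A')=E(h)-o(1)$, and therefore
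\begin{equation}\label{eq:BA}
d_1(B,A)\ge E(h)-o(1).
\end{equation}

We next show that going from $V$ to $A$ through $B$ is almost a shortest route in $d_1$. Fix $\sigma>0$ and let $\tilde A=\med(A-2\sigma,B,A+2\sigma)$. Since $\rk(A,B)=O(N)$, we have $d_1(A,\tilde A)=O(\sigma)$. Define
\[
Y=\max\big(\min(V,B),\min(A+2\sigma,B)\big),\qquad Z=\min\big(\max(V,B),\max(A-2\sigma,B)\big).
\]
Writing $P=V_t$, $Q=\tilde A_t$ and $S=B_t$, we have $Y_t=(P+S)\cap(Q+S)$ and $Z_t=(P\cap S)+(Q\cap S)$. By the isomorphism theorems,
\begin{align*}
\dim\frac{Q}{P\cap Q}&\ge\dim\frac{Q}{Q\cap(P+S)}+\dim\frac{Q\cap S}{P\cap Q\cap S}
=\dim\frac{Q+S}{Y_t}+\dim\frac{Z_t}{P\cap S}\\
&=\dim\frac{Q}{Q\cap S}+\dim\frac{S}{P\cap S}-\dim\frac{Y_t}{S}-\dim\frac{S}{Z_t}.
\end{align*}
Double this inequality, add $\dim P-\dim Q$ to both sides, and integrate. By \eqref{eq:l1},
\begin{equation}\label{eq:between}
d_1(V,\tilde A)\ge d_1(V,B)+d_1(B,\tilde A)-2d_1(Y,B)-2d_1(Z,B).
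\end{equation}

\begin{claim}\label{clm:YZ}
For every fixed $\sigma>0$, we have $d_1(Y,B)=o(1)$ and $d_1(Z,B)=o(1)$.
\end{claim}

Given the claim, \eqref{eq:BA} and \eqref{eq:between} yield $E(f)\ge E(g)+E(h)-O(\sigma)-o(1)$. Since $\sigma$ is arbitrary, the lemma follows.
\end{proof}

We now prove the claim. This is where we use that the gate is a product.

\begin{proof}[Proof of Claim~\ref{clm:YZ}]
We first show that for all $t$,
\begin{align}
(V_t+B_t)\cap(A_{t-2\sigma}+B_t)&\subseteq V_{t-2\sigma}+B_t,\label{eq:inc1}\\
V_{t+2\sigma}\cap B_t&\subseteq(V_t\cap B_t)+(A_{t+2\sigma}\cap B_t).\label{eq:inc2}
\end{align}

For \eqref{eq:inc1}, it suffices to consider $v\in V_t\cap(A_{t-2\sigma}+B_t)$. In the basis of Lemma~\ref{lem:arcs} for $f$, only the tops have smaller degree in $A$ than in $V$. So $A_{t-2\sigma}\subseteq V_{t-2\sigma}+\im f$. Since $\im f\subseteq\im g$, there is $v'\in V_{t-2\sigma}$ such that $x=v-v'\in\im g+B_t$. Then $x\in V_t$ and $(1-g)x\in B_t$. Expand $x$ in the basis of Lemma~\ref{lem:arcs} for $g$, with tops $gb_i$. The only basis vectors in $V_t$ which can lie outside $B_t$ are bottoms. A bottom has the same coefficient in $x$ as in $(1-g)x$. Hence $x\in B_t$, as required.

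For \eqref{eq:inc2}, use the basis for $g$ with tops $(1-g)b_i$. The left side is spanned by basis vectors, and any such vector $e$ outside $V_t$ is a top. Then $e\in\ker g\subseteq\ker f$, so $u_fe=e$. Since $A\le\max(V,u_fV)$, we get $A(e)\le V(e)\le t+2\sigma$, as required.

These inclusions say that $Y$ and $Z$ are unaffected by small changes to $V$. Precisely, for \emph{every} filtration $X$ with $V-\sigma\le X\le V+\sigma$,
\begin{equation}\label{eq:stable}
\begin{aligned}
Y&=\max\big(\min(X+\sigma,B),\min(A+2\sigma,B)\big),\\
Z&=\min\big(\max(X-\sigma,B),\max(A-2\sigma,B)\big).
\end{aligned}
\end{equation}

Fix $\eta>0$ and take $\cP$ from the definition of divisibility. By \eqref{eq:proj} and Lemma~\ref{lem:pyth},
\[
d(B,\pi_\cP V)^2\le D(\cP)-D(g)=o(1),\qquad d(A,\pi_{\cP\cup\{h\}}V)^2\le D(\cP)+D(h)-D(f)=o(1).
\]
So for $y\in\cP$, the operator $u=u_y$ moves both $A$ and $B$ by $o(1)$.

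Express $uY$ by applying $u$ to \eqref{eq:stable} with $X=V$. Express $Y$ by \eqref{eq:stable} with $X=\med(V-\sigma,uV,V+\sigma)$, for which $d(uV,X)^2=2T_y(\sigma)$. Comparing the two expressions by Lemma~\ref{lem:metric}(2),
\[
d(uY,Y)\le d(uV,X)+d(uA,A)+2d(uB,B)\le\sqrt2\,\mu(y)/\sigma+o(1).
\]
Lemma~\ref{lem:pyth}, applied at $Y$, now gives
\[
D(g;Y)\le\sum_{y\in\cP}\tfrac14d(u_yY,Y)^2\le\eta/\sigma^2+o(1).
\]
As $Y$ does not depend on $\eta$, we have $D(g;Y)=o(1)$.

Finally, $B_t\subseteq Y_t\subseteq V_t+B_t$. This shows that $Y$ is near, so $d_1(Y,\pi_gY)=o(1)$. By \eqref{eq:l1}, it also shows that $d_1(V,Y)=d_1(V,B)-d_1(Y,B)$. But $B$ is a nearest $g$-invariant filtration to $V$ in $d_1$, so
\[
d_1(V,B)\le d_1(V,\pi_gY)\le d_1(V,B)-d_1(Y,B)+o(1).
\]
Thus $d_1(Y,B)=o(1)$. The same argument applies to $Z$, using $V_t\cap B_t\subseteq Z_t\subseteq B_t$.
\end{proof}

\subsection{Completing the proof}

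Let
\[
\theta=\lim_{\varepsilon\to0}\ \sup\big\{D(\Gamma)/|\Gamma|:\text{ every leaf of $\Gamma$ has weight at most }\varepsilon|\Gamma|\big\},
\]
where $\Gamma$ ranges over all pieces in all systems. Then $\theta\le1$, and every fine sequence satisfies $D(\Gamma)\le\theta|\Gamma|+o(1)$. Lemma~\ref{lem:fine} says that $\theta=0$.

Call a fine sequence \emph{extremal} if $D(\Gamma)=\theta|\Gamma|+o(1)$. By rescaling, there is an extremal sequence of weight $1$. Suppose that an extremal sequence is cut into boundedly many pieces $\Gamma_j$, and let $\cP$ be the set of their outputs. Then
\begin{equation}\label{eq:tight}
D(\Gamma)\le D(\cP)\le\sum_jD(\Gamma_j)\le\theta|\Gamma|+o(1).
\end{equation}
So every $\Gamma_j$ is extremal, and $D(\cP)=D(\Gamma)+o(1)$. By Lemma~\ref{lem:cut}, a formula can be cut into pieces of arbitrarily small constant weight, which makes $\sum_{y\in\cP}\mu(y)^2$ arbitrarily small. Hence every extremal sequence of formulas is divisible.

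We first deal with long paths, starting with conjunctions.

\begin{claim}\label{clm:and}
Every fine sequence of conjunctions of leaves satisfies $D=o(1)$.
\end{claim}

\begin{proof}
Define $\theta_\wedge$ and extremality as above, using conjunctions only. The reasoning of \eqref{eq:tight} applies to every partition of the leaves into boundedly many groups. So each subconjunction of an extremal conjunction is extremal and divisible.

Suppose that $\theta_\wedge>0$. Write an extremal conjunction of weight $1$ as $g_1\cdots g_m$, with $|g_j|=1/m+o(1)$. Apply Lemma~\ref{lem:gate} to the products $(g_1\cdots g_{j-1})g_j$. With \eqref{eq:moments} and \eqref{eq:lower}, this gives
\[
\sqrt2\ge E(g_1\cdots g_m)\ge\sum_jE(g_j)-o(1)\ge c_{\theta_\wedge/2}\sqrt m-o(1),
\]
which fails for a large constant $m$.
\end{proof}

\begin{claim}\label{clm:path}
Every sequence of contexts of weight $1$ whose largest side has weight $o(1)$ satisfies $D=o(1)$.
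\end{claim}

\begin{proof}
Each side has mass at most $K$ times its weight. So by Claim~\ref{clm:and}, any product of distinct sides, some of them complemented, has $D=o(1)$. In particular, $D(\alpha)=o(1)$.

Split the spine into $m$ segments of weight at most $2/m$, which compute $\alpha_jz+\beta_j$ and are numbered from the root. Then $\beta=\sum_j\gamma_j\beta_j$, where $\gamma_j=\alpha_1\cdots\alpha_{j-1}$ has $E(\gamma_j)=o(1)$. By \eqref{eq:rules} and \eqref{eq:moments},
\[
E(\beta)\le2\lambda+\sum_j\big(R_{\gamma_j}(\lambda)+R_{\beta_j}(\lambda)\big)\le2\lambda+\frac{4K^2}{m\lambda^3}+o(1).
\]
Choosing $\lambda$ small and then $m$ large shows that $E(\beta)=o(1)$. So $D(\beta)=o(1)$ by \eqref{eq:moments}, and Lemma~\ref{lem:pyth} finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fine}]
Suppose that $\theta>0$. By Claim~\ref{clm:path}, there is $\varepsilon_0>0$ such that
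\begin{equation}\label{eq:eps}
D(\Gamma)\le\theta|\Gamma|/2\quad\text{for every context $\Gamma$ whose sides all have weight at most }\varepsilon_0|\Gamma|.
\end{equation}
So an extremal sequence of contexts of weight $1$ eventually has a side of weight more than $\varepsilon_0$. This side is extremal by \eqref{eq:tight}. After rescaling, there is therefore an extremal sequence of \emph{formulas} of weight $1$.

Let $e$ be the infimum of $\liminf E(\Phi)$ over all such sequences. It is positive by \eqref{eq:lower}. Every extremal sequence of formulas $G$ satisfies $E(G)\ge e\sqrt{|G|}-o(1)$. Fix an extremal sequence $\Phi$ of weight $1$ with $E(\Phi)\le1.1e$.

We observe that if $f$ is a subformula of an extremal formula $G$, then
\begin{equation}\label{eq:mono}
E(G)\ge E(f)-o(1).
\end{equation}
Indeed, cut $G$ into $f$ and a context. By \eqref{eq:tight} and \eqref{eq:proj}, the near filtration $X=\pi_GV$ has $d(X,\pi_fX)=o(1)$. Hence $E(f)\le d_1(V,\pi_fX)\le E(G)+o(1)$.

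Walk from the root of $\Phi$ to a leaf, always moving to a child of largest weight. The sides of this path have weight at most $1/2$. Fix $0<\eta<1$ with $3\sqrt\eta/\varepsilon_0\le0.05$, and let $h_1,\dots,h_m$ be the sides of weight more than $\eta$, numbered from the root. Since $m\le1/\eta$, we may pass to a subsequence on which $m$ is constant. We claim that eventually
\begin{equation}\label{eq:sides}
\sum_i\sqrt{|h_i|}\ge1.3 .
\end{equation}
This is clear if $m\ge2/\sqrt\eta$. Otherwise, consider the at most $m+1$ contexts into which the $h_i$ split the path. They are extremal, and their sides have weight at most $\eta$. By \eqref{eq:eps}, each eventually has weight less than $\eta/\varepsilon_0$. Hence $\sum_i|h_i|\ge0.95-o(1)$, and \eqref{eq:sides} follows from $\sqrt{|h_i|}\ge\sqrt2\,|h_i|$.

Let $f_i$ be the gate at which $h_i$ joins the path, and let $g_i$ be its other input. The formulas $f_i,g_i,h_i$ are extremal, so Lemma~\ref{lem:gate} gives $E(f_i)\ge E(g_i)+E(h_i)-o(1)$. By \eqref{eq:mono}, $E(\Phi)\ge E(f_1)-o(1)$ and $E(g_i)\ge E(f_{i+1})-o(1)$. Adding these inequalities,
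\[
1.1e\ge E(\Phi)\ge\sum_iE(h_i)-o(1)\ge1.3e-o(1).
\]
This contradiction shows that $\theta=0$.
\end{proof}

\section{Open problems}

Several questions remain.
\begin{itemize}
\item What is the right exponent in Theorem~\ref{thm:coin}? In particular, is Valiant's amplifier optimal among all formulas?
\item Does Theorem~\ref{thm:fourier} hold over every finite basis? Corollary~\ref{cor:sqrt} applies to arbitrary gates, but Lemma~\ref{lem:gate} uses the form of the binary ones.
\item Does a decision tree which queries polynomials of degree $\Delta$ need depth close to $(\Delta\delta)^{-2}$ to solve the coin problem? Corollary~\ref{cor:sqrt} and Lemma~\ref{lem:robust} show this for non-adaptive queries.
\end{itemize}

\begin{thebibliography}{LSSTV19}\small

\bibitem[Agr20]{Agr20} R.~Agrawal. Coin theorems and the Fourier expansion. \emph{Chicago J. Theoret. Comput. Sci.}, 2020. arXiv:1906.03743.

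\bibitem[Bop89]{Bop89} R.~B.~Boppana. Amplification of probabilistic Boolean formulas. \emph{Advances in Computing Research} 5, 1989. Preliminary version in FOCS 1985.

\bibitem[BV10]{BV10} J.~Brody and E.~Verbin. The coin problem, and pseudorandomness for branching programs. FOCS 2010.

\bibitem[CHLT19]{CHLT19} E.~Chattopadhyay, P.~Hatami, S.~Lovett and A.~Tal. Pseudorandom generators from the second Fourier level and applications to $\AC^0$ with parity gates. ITCS 2019.

\bibitem[CKSV19]{CKSV19} P.~Chatterjee, M.~Kumar, A.~She and B.~L.~Volk. Quadratic lower bounds for algebraic branching programs and formulas. Preprint, 2019; \emph{Computational Complexity} 31, 2022.

\bibitem[Cor14]{Cor14} C.~Cornut. Filtrations and buildings. arXiv:1411.5567, 2014.

\bibitem[CS12]{CS12} A.~Chattopadhyay and R.~Santhanam. Lower bounds on interactive compressibility by constant-depth circuits. FOCS 2012.

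\bibitem[DZ97]{DZ97} M.~Dubiner and U.~Zwick. Amplification by read-once formulas. \emph{SIAM J. Comput.} 26(1), 1997.

\bibitem[FMP82]{FMP82} M.~J.~Fischer, A.~R.~Meyer and M.~S.~Paterson. $\Omega(n\log n)$ lower bounds on length of Boolean formulas. \emph{SIAM J. Comput.} 11(3), 1982.

\bibitem[GKR12]{GKR12} A.~Ganor, I.~Komargodski and R.~Raz. The spectrum of small DeMorgan formulas. ECCC TR12-174, 2012.

\bibitem[Khr71]{Khr71} V.~M.~Khrapchenko. A method of determining lower bounds for the complexity of $\Pi$-schemes. \emph{Mat. Zametki} 10(1), 1971.

\bibitem[LSSTV19]{LSSTV19} N.~Limaye, K.~Sreenivasaiah, S.~Srinivasan, U.~Tripathi and S.~Venkitesh. A fixed-depth size-hierarchy theorem for $\AC^0[\oplus]$ via the coin problem. STOC 2019. arXiv:1809.04092.

\bibitem[MO90]{MO90} T.~Matsuki and T.~Oshima. Embeddings of discrete series into principal series. In \emph{The Orbit Method in Representation Theory}, Birkh\"auser, 1990.

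\bibitem[OS15]{OS15} I.~C.~Oliveira and R.~Santhanam. Majority is incompressible by $\AC^0[p]$ circuits. CCC 2015.

\bibitem[Raz87]{Raz87} A.~A.~Razborov. Lower bounds on the size of bounded depth circuits over a complete basis with logical addition. \emph{Math. Notes} 41(4), 1987.

\bibitem[Smo93]{Smo93} R.~Smolensky. On representations by low-degree polynomials. FOCS 1993.

\bibitem[Stu03]{Stu03} K.-T.~Sturm. Probability measures on metric spaces of nonpositive curvature. \emph{Contemporary Mathematics} 338, 2003.

\bibitem[Tal17]{Tal17} A.~Tal. Tight bounds on the Fourier spectrum of $\AC^0$. CCC 2017.

\bibitem[Val84]{Val84} L.~G.~Valiant. Short monotone formulae for the majority function. \emph{J. Algorithms} 5(3), 1984.

\end{thebibliography}
\end{document}
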